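\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Symbiotic liquids]{Symbiotic liquids: the liquid--vapor transition for quantum and classical particles with finite-range pair interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two gases with repulsive self-interaction can be held together by their mutual attraction. We show that this mechanism produces a first-order phase transition at positive temperature. We consider quantum and classical mixtures in $\R^d$, $d\ge2$, with hard-core self-interaction and an attractive interspecies pair potential of large but fixed finite range. Whenever van der Waals theory predicts that exactly two phases coexist, the exact density has a jump close to the predicted one. The same holds for one species, in particular for hard spheres with a Kac attraction and for the square-well fluid with a wide well. The proof uses strong subadditivity of entropy and random tilings in place of cluster expansions. It needs no information on the structure of the dense phase.
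\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a mixture of two atomic species in $\R^d$, $d\ge2$, with Hamiltonian
\begin{equation}\label{H2}
H=\sum_{a=1}^2\Big(-\sum_i\frac{\Delta_{x^a_i}}{2m_a}+\sum_{i<j}v_a(x^a_i-x^a_j)\Big)-\alpha\sum_{i,j}\gamma^dJ\big(\gamma(x^1_i-x^2_j)\big).
\end{equation}
Each species consists of bosons or of fermions. We also allow both species to be classical, in which case the Laplacians are omitted. The self-interactions $v_a$ are radial, measurable and repulsive, with a hard core and finite range:
\[
0\le v_a\le\infty,\qquad v_a=\infty\ \text{ for }|x|<r_0,\qquad v_a=0\ \text{ for }|x|\ge R_0,
\]
where $0<r_0\le R_0$. The interspecies attraction has strength $\alpha>0$ and range of order $\gamma^{-1}$. Its profile $J\ge0$ is even, bounded, compactly supported and Riemann integrable. We assume that $\int J=1$ and that $J$ is bounded below by a positive constant near the origin.

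Neither species can bind by itself. Lin and Wei \cite{LW} studied such mixtures in the Gross--Pitaevskii approximation, with coupling constants $U_{11},U_{22}\ge0>U_{12}$. They proved that localized states, called symbiotic solitons, exist in two and three dimensions exactly when $|U_{12}|>\sqrt{U_{11}U_{22}}$. They also discussed Bose--Fermi mixtures. Behind these results lies the question whether interspecies attraction creates a stable, self-bound phase of matter. The Gross--Pitaevskii energy cannot decide this, since in three dimensions it is unbounded below in precisely this regime. Petrov \cite{P} predicted that the mixture forms a liquid. Drops have since been observed \cite{Ca,Se}, and simulations show liquid--vapor coexistence at positive temperature \cite{SPG}. We prove that such coexistence occurs for \eqref{H2} when $\gamma$ is small and fixed.

A second motivation is the corresponding problem for one species,
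\begin{equation}\label{H1}
H=-\sum_i\frac{\Delta_{x_i}}{2m_1}+\sum_{i<j}\Big(v_1(x_i-x_j)-\alpha\gamma^dJ\big(\gamma(x_i-x_j)\big)\Big).
\end{equation}
This is the model of van der Waals and Kac. Lebowitz and Penrose \cite{LP}, and Lieb \cite{L} in the quantum case, showed that it has a liquid--vapor transition in the limit $\gamma\to0$. It is a long-standing problem, even for classical hard spheres, whether the transition is present for some $\gamma>0$ (cf.~\cite{LMP,Pr,HJLP}).

We treat \eqref{H2} and \eqref{H1} together. For two species let $\bar1=2$ and $\bar2=1$, and for one species let $\bar1=1$. Fix a temperature $T>0$. The pressure at chemical potentials $\mu=(\mu_a)$ is the limit along large cubes
\[
p_\gamma(\mu)=\lim\frac{T}{|\Lambda|}\log\operatorname{Tr}e^{-(H-\mu\cdot N)/T},
\]
with the usual configuration integral in the classical case. It is convex, and its subdifferential $\p p_\gamma(\mu)$ is the set of equilibrium densities. A first-order transition is a point where this set has more than one element.

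Let $p^a$ be the pressure of species $a$ without attraction, and let $f_a(r)=\sup_\nu(\nu r-p^a(\nu))$ be its free energy density. The van der Waals pressure is
\begin{equation}\label{vdw}
p_0(\mu)=\max_\rho\big(\mu\cdot\rho-F(\rho)\big),\qquad F(\rho)=\sum_af_a(\rho_a)-\frac\alpha2\sum_a\rho_a\rho_{\bar a}.
\end{equation}
Our hypothesis on a pair $(\alpha_0,\mu^0)$ is the following:
\begin{equation}\label{hyp}
\text{at $(\alpha_0,\mu^0)$, the problem \eqref{vdw} has exactly two maximizers $\rho^-,\rho^+$.}
\end{equation}
We can label them so that $\rho^-_a<\rho^+_a$ for all $a$. Indeed, for two species they differ in both coordinates because $F$ is convex in each. If they were not ordered, exchanging their second coordinates would lower $F(\rho^-)+F(\rho^+)$. We write $|\rho|=\sum_a\rho_a$, and $\one$ is the vector whose entries are all $1$. Our main result is

\begin{theorem}\label{t1}
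Assume \eqref{hyp}. For every $\eta>0$ there is $\ve>0$ with the following property. If $0<\gamma<\ve$, $|\alpha-\alpha_0|<\ve$ and $|\mu-\mu^0|<\ve$, then for some $t\in(-\eta,\eta)$ the set $\p p_\gamma(\mu+t\one)$ is within Hausdorff distance $\eta$ of the segment $[\rho^-,\rho^+]$. In particular, for every small $\gamma>0$ there is a first-order transition at which the density of each species jumps.
\end{theorem}

The functions $f_a$ are not known explicitly, but \eqref{hyp} can be verified for almost all parameters in the relevant ranges. For two species, call $(\alpha,\lambda)$ a \emph{coexistence pair} if \eqref{hyp} holds at $(\alpha,\mu^0)$ for some $\mu^0$ with $\mu^0_1-\mu^0_2=\lambda$. For bosons in $\R^3$ put $U_{aa}=4\pi\mathfrak a_a/m_a$, where $\mathfrak a_a$ is the scattering length of species $a$.

\begin{theorem}\label{t2}
Consider the mixture \eqref{H2}.
\begin{itemize}
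\item[(i)] For every $T>0$ there is $\alpha_1$ such that almost every point of $(\alpha_1,\infty)\times(-1,1)$ is a coexistence pair.
\item[(ii)] Assume either that $d=3$, both species are bosons and
\begin{equation}\label{symb}
\alpha_*>\sqrt{U_{11}U_{22}},
\end{equation}
or that $d=2$, at least one species is bosonic and $\alpha_*>0$. Then there are $T_0,c,C>0$ and a neighborhood of $(\alpha_*,0)$ such that, for every $T<T_0$, almost every point of this neighborhood is a coexistence pair with $|\rho^-|\le CT$ and $|\rho^+|\ge c$.
\end{itemize}
\end{theorem}

Condition \eqref{symb} is the condition of \cite{LW} with $U_{12}=-\alpha_*$. It thus leads to a dense phase in equilibrium with an almost empty vapor. For one species we have

\begin{theorem}\label{t3}
Consider the system \eqref{H1} and fix $T>0$. For all but countably many $\alpha_0$, hypothesis \eqref{hyp} holds at every $\mu^0$ where $p_0$ is not differentiable. Such a point exists whenever $F$ is not convex, and so for all large $\alpha_0$.

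In particular, for all large $R$ the classical square-well fluid, whose pair potential equals $+\infty$ for $|x|<1$, $-1$ for $1\le|x|<R$ and $0$ for $|x|\ge R$, has a first-order transition at every temperature in a nonempty open interval.
\end{theorem}

\begin{remark}
We use ``liquid'' for the dense phase, and do not determine whether it is a normal fluid, a superfluid or a crystal. The attraction must have a much longer range than the repulsion, so the dilute regime of \cite{P} is not covered.
\end{remark}

Earlier proofs of condensation in the continuum rely on special features of the interaction. Ruelle \cite{R} used the symmetry of the Widom--Rowlinson model, and Johansson \cite{J} treated slowly decaying potentials on the line. Lebowitz, Mazel and Presutti \cite{LMP} obtained a transition at fixed $\gamma$ after replacing the hard core by a four-body repulsion of range $\gamma^{-1}$. A quantum version of their model is studied in \cite{BKMP}. The closest result is due to He, Jauslin, Lebowitz and Peled \cite{HJLP}. They treat classical particles with a general repulsion, but modify the interactions by means of a fixed partition of space into cubes. This gives reflection positivity at the expense of translation invariance. As far as we know, Theorem \ref{t1} is the first result of this kind for the unmodified potentials \eqref{H2} and \eqref{H1}.

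The difficulty is that no symmetry relates the two phases. A Peierls argument then requires the free energy of each phase, in a region of arbitrary shape, with a small boundary error and no volume error at all. Pirogov--Sinai theory obtains this from a cluster expansion (cf.~\cite{Z,Pr}), which is not available for dense hard spheres or for a superfluid. We obtain it by covering space with random translates of the region and gluing the visible parts of the state together. The tiling is Matheron's dead leaves model (cf.~\cite{BGR}), and the entropy estimate is a form of Shearer's inequality \cite{CGFS}. Strong subadditivity was combined with tilings in \cite{HLS} to prove the existence of thermodynamic limits. Our coarse graining follows \cite{LP,LMP}.

The paper is arranged as follows. In Section 2 we show how to cut, glue and condition states. Section 3 contains the lower bounds for the free energy, the main one being Theorem \ref{leaves}. Theorem \ref{t1} is proved in Section 4, and Theorems \ref{t2} and \ref{t3} in Section 5.

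In Sections 2--4, the letters $C,c$ denote positive constants depending only on $d,m_a,v_a,J,T,\alpha_0,\mu^0$. Constants $C'$ may also depend on $\gamma$. The symbol $o(1)$ denotes a quantity which tends to zero as $(\gamma,\alpha,\mu)\to(0,\alpha_0,\mu^0)$, uniformly in all states, configurations and regions.

\section{Free Energy Approach: Cutting and Gluing of States}

Dividing $H$ and $\mu$ by $T$, we take $T=1$ until Section 5. Rescaling $\gamma$, we assume that $J$ vanishes for $|x|\ge1/2$. For one species we write the attraction as $-\frac\alpha2\sum_{i,j}$, including $i=j$. This only shifts $\mu$ by $O(\gamma^d)$.

A \emph{region} is a finite union of cubes of a cubic grid of mesh at least $1$. We write $|D|$ for its volume and $|\p D|$ for its surface area. A quantum \emph{state} on a region $\Lambda$ is a density matrix on the Fock space over $\Lambda$ which commutes with the number of particles of each species and has finite energy. No boundary condition is imposed, so the kinetic energy is the Neumann form. A classical state is a probability density with respect to $\prod_a(N_a!)^{-1}\prod_idx^a_i$, with finite energy and entropy. In both cases a state $\omega$ gives a law of the particle positions, whose expectation we denote by $\langle\cdot\rangle_\omega$. All configurations respect the hard cores, so a unit cube contains at most $C$ particles.

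For a subregion $D\subset\Lambda$, let $\omega_D$ be the restriction of $\omega$ to $D$. Define
\[
K_D(\omega)=(\text{kinetic energy of }\omega_D)+\Big\langle\sum_a\sum_{i<j}v_a(x^a_i-x^a_j)\Big\rangle_{\omega_D}-S(\omega_D),
\]
where $S$ is the entropy. The kinetic energy is additive in $D$, and $v_a\ge0$. The entropy is strongly subadditive (\cite{LR}; see \cite{AM,HLS} for fermions). Hence
\begin{equation}\label{super}
K_{D\cup D'}(\omega)+K_{D\cap D'}(\omega)\ge K_D(\omega)+K_{D'}(\omega),\qquad K_\emptyset(\omega)=0.
\end{equation}
In particular, $K$ is superadditive. On a cube of side between $1$ and $2$ we have $K\ge-C$, because the number of particles is bounded and the Neumann heat kernel has finite trace. Thus all terms in \eqref{super} are finite.

The restriction of $\omega$ to a cube $B$ is a mixture $\sum_Np_N\omega_N$ of states with fixed particle numbers. There are at most $C|B|^2$ terms, so
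\begin{equation}\label{number}
K_B(\omega)\ge\sum_Np_NK_B(\omega_N)-C\log(2|B|).
\end{equation}

\begin{lemma}\label{glue}
Let $\omega_i$ be states on finitely many disjoint regions $P_i$ of the same grid. There is a state $\omega'$ on $P=\bigcup P_i$, satisfying the Dirichlet condition, such that
\[
K_P(\omega')\le\sum_i\big(K_{P_i}(\omega_i)+C|\p P_i|\big).
\]
Its positions are obtained from independent samples of the $\omega_i$ by deleting some particles within distance $R_0+1$ of the boundaries $\p P_i$.
\end{lemma}

\begin{proof}
We modify each $\omega_i$ so that no particle lies within distance $R_0$ of $\p P_i$, and then take the product. In the classical case we delete the particles in this layer. The energy does not increase. By subadditivity, the entropy falls by at most the entropy of the layer, which is at most $C|\p P_i|$.

In the quantum case choose Lipschitz functions $\chi,\xi\ge0$ with $\chi^2+\xi^2=1$ and $|\nabla\chi|+|\nabla\xi|\le C$. We take $\chi=0$ within distance $R_0$ of $\p P_i$, and $\xi=0$ beyond distance $R_0+1$. The isometry $\psi\mapsto\chi\psi\oplus\xi\psi$ lifts to an isometry of the Fock space into the tensor product of two copies. Let $\omega_\chi,\omega_\xi$ be the marginals of the image of $\omega_i$ (cf.~\cite{HLS}). In $\omega_\chi$ each particle is kept independently with probability $\chi^2$, and $\omega_\xi$ contains the others. We have
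\[
|\nabla(\chi\psi)|^2+|\nabla(\xi\psi)|^2=|\nabla\psi|^2+(|\nabla\chi|^2+|\nabla\xi|^2)|\psi|^2.
\]
Together with $v_a\ge0$ and subadditivity of entropy, this gives
\[
K_{P_i}(\omega_\chi)+K_{P_i}(\omega_\xi)\le K_{P_i}(\omega_i)+C|\p P_i|.
\]
Divide $P_i$ into cubes of side between $1$ and $2$. The state $\omega_\xi$ is the vacuum on all but $C|\p P_i|$ of them. Hence $K_{P_i}(\omega_\xi)\ge-C|\p P_i|$, and $\omega_\chi$ is the required modification.
\end{proof}

Let $\F_\Lambda(\omega)$ be the full free energy, that is, $K_\Lambda(\omega)$ plus the expectation of the attraction and of $-\mu\cdot N$. Its minimum is $-\log Z_\Lambda$ and is attained by the Gibbs state. Divide a cube $B'$ into $j^d$ copies of a cube $B$. The attraction across the faces is at most $C'j^d|\p B|$ in absolute value. So superadditivity and Lemma \ref{glue} give $|\log Z_{B'}-j^d\log Z_B|\le C'j^d|\p B|$. By the usual subadditivity argument the pressure exists, it is the same for Dirichlet and Neumann conditions, and
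\begin{equation}\label{surface}
\big|\log Z_B-p_\gamma(\mu)|B|\big|\le C'|\p B|
\end{equation}
for all cubes $B$ of side at least $1$. The constant is locally uniform in $\mu$. Without attraction, \eqref{surface} holds with the pressure $\sum_ap^a(\mu_a)$ and a constant independent of $\gamma$.

The next lemma replaces the union bound. It allows us to choose among several lower bounds after looking at the configuration. Here $\nabla$ is the gradient in all particle positions.

\begin{lemma}\label{select}
Let $\Phi_i$ be finitely many bounded Lipschitz functions of the configuration, and let $\pi_i>0$ satisfy $\sum_i\pi_i\le1$. Suppose that $\F_\Lambda(\omega)\ge\langle\Phi_i\rangle_\omega$ for all $i$ and all states $\omega$. Then every state satisfies
\[
\F_\Lambda(\omega)\ge\Big\langle\max_i\Big(\Phi_i-2\log\frac1{\pi_i}-C\|\nabla\Phi_i\|_\infty^2\Big)\Big\rangle_\omega.
\]
\end{lemma}

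\begin{proof}
Let $C_0=\max_a(8m_a)^{-1}$, and $C_0=0$ in the classical case. Set
\[
\tilde\Phi_i=\Phi_i-\log\frac1{\pi_i}-C_0\|\nabla\Phi_i\|_\infty^2,\qquad\chi_i^2=\frac{\pi_ie^{\tilde\Phi_i}}{\sum_j\pi_je^{\tilde\Phi_j}}.
\]
Define $q_i=\langle\chi_i^2\rangle_\omega$ and $\omega_i=\chi_i\omega\chi_i/q_i$. Since $\sum_i|\nabla\chi_i|^2\le\frac14\sum_i\chi_i^2|\nabla\Phi_i|^2$, the mean energy of the $\omega_i$ exceeds that of $\omega$ by at most $C_0\sum_iq_i\|\nabla\Phi_i\|_\infty^2$. Moreover, $\omega=\sum_i\omega^{1/2}\chi_i^2\omega^{1/2}$, and the $i$th term has the same nonzero eigenvalues as $q_i\omega_i$. (In the classical case it equals $q_i\omega_i$.) Thus
\[
S(\omega)\le\sum_iq_i\Big(S(\omega_i)+\log\frac1{q_i}\Big)\le\sum_iq_i\Big(S(\omega_i)+\log\frac1{\pi_i}\Big).
\]
Applying the hypothesis to each $\omega_i$, we get $\F_\Lambda(\omega)\ge\langle\sum_i\chi_i^2\tilde\Phi_i\rangle_\omega$. Finally,
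\[
\sum_i\chi_i^2\tilde\Phi_i=\log\sum_j\pi_je^{\tilde\Phi_j}+\sum_i\chi_i^2\log\frac{\chi_i^2}{\pi_i}\ge\max_j\big(\tilde\Phi_j+\log\pi_j\big).\qedhere
\]
\end{proof}

\section{Lower Bounds for the Free Energy}

In this section and the next we multiply lengths by $\gamma$ and free energies by $\gamma^d$. The pressure is unchanged. A \emph{cell} is a cube $z+[0,1)^d$ with $z\in\Z^d$, and distances between cells are measured in the maximum norm. We identify a set of cells with its union.

Let $n_a=\gamma^d\sum_i\delta_{x^a_i}$. For a state $\omega$ on $\Lambda$ and a set of cells $D\subset\Lambda$, put
\[
\E_D=-\sum_a\int_D\Big(\mu_a+\frac\alpha2J*n_{\bar a}\Big)dn_a,\qquad\F_D(\omega)=K_D(\omega)+\langle\E_D\rangle_\omega.
\]
Here $J*n_{\bar a}$ involves all particles in $\Lambda$. So $\E_D$ is additive in $D$, the functional $\F_D$ is superadditive, and $\F_\Lambda$ is the full free energy.

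Fix a smooth, even, compactly supported probability density $k$, and define the local densities
\[
u_a=k_\gamma*n_a,\qquad k_\gamma(x)=\gamma^{-d/2}k(x/\sqrt\gamma).
\]
By the hard cores, $0\le u_a\le\bar\rho$ for a constant $\bar\rho$, which we take larger than the close-packing densities. Consider two cells $z,z'$ and two configurations, possibly equal, with measures $n,n'$ and local densities $u,u'$. Then
\begin{equation}\label{weak}
\begin{gathered}
n_a(z)=\int_zu_a+o(1),\\
\iint_{z\times z'}J(x-y)\,dn_a(x)\,dn'_b(y)=\iint_{z\times z'}J(x-y)u_a(x)u'_b(y)\,dx\,dy+o(1).
\end{gathered}
\end{equation}
For Lipschitz $J$ this holds because $\int_z\psi\,dn_a-\int_z\psi u_a=O(\sqrt\gamma)$ for bounded Lipschitz $\psi$. A Riemann integrable $J$ lies between two Lipschitz functions which are arbitrarily close in $L^1$, so \eqref{weak} holds in general.

We first compare $\F_D$ with the van der Waals functional. Hypothesis \eqref{hyp} is not needed for the next two lemmas. Fix $M>\max_a|\mu^0_a|+\alpha_0\bar\rho$, let $\sigma\in\{1,2\}$ be the number of species, and write $p_0$ for the value of \eqref{vdw} at $(\alpha_0,\mu^0)$. Define the Lipschitz functions
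\begin{gather*}
f^M_a(r)=\max_{|\nu|\le M}\big(\nu r-p^a(\nu)\big),\qquad g_a(r)=f^M_a(r)-\mu^0_ar+p_0/\sigma,\\
w_a(r,r')=g_a(r)+g_{\bar a}(r')-\alpha_0rr'.
\end{gather*}
Then $w_a\ge0$ on $[0,\bar\rho]^2$, and its zeros are exactly the points $(\rho_a,\rho_{\bar a})$ with $\rho$ a maximizer of \eqref{vdw}.

To see this, first use $f_a$ in place of $f_a^M$. For two species the assertion is then the definition of $p_0$. For one species it follows from $-rr'=\frac12(r-r')^2-\frac12r^2-\frac12r'^2$. Now let $(r,r')$ minimize the truncated function $w_a$. Then $r\in\p p^a(\nu)$ for $\nu=\mu^0_a+\alpha_0r'\in(-M,M)$, so $f^M_a(r)=f_a(r)$. The same holds for $r'$. Since $f_a^M\le f_a$, the truncation changes neither the minimum nor the minimizers.

Set
\begin{align*}
W(x)&=\frac12\sum_a\int J(x-y)\,w_a\big(u_a(x),u_{\bar a}(y)\big)\,dy\ \ge0,\\
I(U)&=\frac12\sum_a\int_U\int_{\R^d\setminus U}J(x-y)\big[g_a(u_a(x))-g_a(u_a(y))\big]\,dy\,dx.
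\end{align*}

\begin{lemma}\label{local}
For every state $\omega$ on $\Lambda$ and every set of cells $U\subset\Lambda$,
\[
\F_U(\omega)\ge-(p_0+o(1))|U|+\Big\langle\int_UW+I(U)\Big\rangle_\omega.
\]
\end{lemma}

\begin{proof}
Divide all cells into equal cubes $B$ of side comparable to $\gamma^{3/4}$, and let $\tilde u_a=n_a(B)/|B|$ on $B$. Apply \eqref{number} in each $B\subset U$. For each value of the particle numbers, use \eqref{surface} without attraction, with the best chemical potentials in $[-M,M]$. Since the microscopic side of $B$ tends to infinity, we obtain
\[
K_U(\omega)\ge\Big\langle\sum_a\int_Uf^M_a(\tilde u_a)\Big\rangle_\omega-o(1)|U|.
\]
We have $|u_a-k_\gamma*\tilde u_a|\le C\gamma^{1/4}$. By Jensen's inequality, $\int_Uf^M_a(u_a)\le\int_Uf^M_a(\tilde u_a)+o(1)|U|$. With \eqref{weak} this yields
\[
\F_U(\omega)+(p_0+o(1))|U|\ge\Big\langle\sum_a\int_U\Big(g_a(u_a)-\frac{\alpha_0}2u_a\,J*u_{\bar a}\Big)\Big\rangle_\omega.
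\]
Since $J$ is even and $\int J=1$, the quantity in the expectation equals $\int_UW+I(U)$.
\end{proof}

For one species the following lemma is due to \cite{LP,L}.

\begin{lemma}\label{limit}
We have $p_\gamma(\mu)=p_0+o(1)$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{local} with $U=\Lambda$ a large cube. For the lower bound let $\rho$ be a maximizer of \eqref{vdw}, so that $\rho_a\in\p p^a(\nu_a)$ with $\nu_a=\mu_a^0+\alpha_0\rho_{\bar a}$. Fix $\ve>0$ and a cube $B$ whose microscopic side is large and independent of $\gamma$. Consider the Gibbs states of species $a$ in $B$, without attraction, at the chemical potentials $\nu_a\pm\ve$. By convexity and \eqref{surface}, some mixture of these two states has mean density within $\ve$ of $\rho_a$ and satisfies $K_B\le(f_a(\rho_a)+C\ve)|B|$.

Glue independent copies of these states by Lemma \ref{glue}. As $\gamma\to0$, pairs in the same cube contribute nothing to the attraction per unit volume, and the other pairs give a Riemann sum for $\int J$. Hence $\liminf p_\gamma(\mu)\ge\mu^0\cdot\rho-F(\rho)-C\ve$.
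\end{proof}

From now on we assume \eqref{hyp}. The deviation from the phase $s\in\{+,-\}$ is
\[
\zeta^s(x)=\sum_a|u_a(x)-\rho^s_a|.
\]
In the following Peierls estimate it is essential that the exponent of $\delta$ is less than $1$.

\begin{lemma}\label{peierls}
There is $c>0$ with the following property. For every $\delta\in(0,1)$ and all sufficiently large integers $A$, if $Q^*$ is a cube of $(3A)^d$ cells and $\int_{Q^*}\zeta^s>\delta A^d$ for both signs $s$, then
\[
\int_{Q^*}W\ge c\,\delta^{1-1/d}A^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $X=\int_{Q^*}W$. Divide the cells into equal cubes $b$ of a fixed small size. We choose the size so that $J\ge c$ on $b-b'$ whenever $b,b'$ are equal or share a face. For such pairs put
\[
X_{bb'}=\sum_a\iint_{b\times b'}w_a\big(u_a(x),u_{\bar a}(y)\big)\,dx\,dy.
\]
The sum of the $X_{bb'}$ over pairs in $Q^*$ is at most $CX$.

Let $s_a(x)$ be a sign which minimizes $|u_a(x)-\rho_a^s|$. Since $w_a$ is continuous and has only two zeros, for every $\ve>0$ we have
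\begin{equation}\label{wells}
|u_a(x)-\rho_a^{s_a(x)}|\le\ve+C_\ve w_a\big(u_a(x),u_{\bar a}(y)\big).
\end{equation}
Also $w_a(u_a(x),u_{\bar a}(y))\ge c$ whenever $s_a(x)\ne s_{\bar a}(y)$. Let $\theta_{a,b}$ be the fraction of $b$ on which $s_a=+$. Then
\[
\theta_{a,b}(1-\theta_{\bar a,b'})+(1-\theta_{a,b})\theta_{\bar a,b'}\le CX_{bb'}.
\]
The left side dominates both $|\theta_{a,b}-\theta_{\bar a,b'}|$ and $\min(\theta_{a,b},1-\theta_{a,b})$. So there are $\theta_b\in\{0,1\}$ with
\[
|\theta_{a,b}-\theta_b|\le CX_{bb},\qquad|\theta_b-\theta_{b'}|\le C(X_{bb}+X_{bb'}+X_{b'b'}).
\]
Thus at most $CX$ faces separate cubes with different values of $\theta_b$. By the isoperimetric inequality in a cubic grid \cite{BL}, the less frequent value occupies a volume at most $CX^{d/(d-1)}$. If $s$ corresponds to the more frequent value, \eqref{wells} gives
\[
\delta A^d<\int_{Q^*}\zeta^s\le C\ve A^d+C_\ve X+CX^{d/(d-1)}.
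\]
Choose $\ve$ so that $C\ve=\delta/3$. Then either $X\ge\delta A^d/(3C_\ve)$ or $X\ge c\,\delta^{1-1/d}A^{d-1}$. For large $A$ the first alternative implies the second.
\end{proof}

The error in Lemma \ref{local} is proportional to the volume, so that lemma can only be used near interfaces. The next theorem contains the exact pressure and has no volume error. Let $\Sigma(D)$ be the set of cells which lie within distance $3$ of both $D$ and its complement.

\begin{theorem}\label{leaves}
For every state $\omega$ on $\Lambda$, every nonempty set of cells $D\subset\Lambda$ and each sign $s$,
\[
\F_D(\omega)\ge-p_\gamma(\mu)|D|-C\Big\langle\int_{\Sigma(D)}\zeta^s+\frac{|\Sigma(D)|}{|D|}\int_D\zeta^s\Big\rangle_\omega-o(1)|\Sigma(D)|.
\]
\end{theorem}

\begin{proof}
Let $\Lambda'$ be a large cube of cells. Let $t_1,t_2,\dots$ be independent and uniformly distributed on the set of $t\in\Z^d$ for which $D+t$ meets $\Lambda'$. Almost surely, finitely many of the \emph{pieces}
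\[
P_i=\big(\Lambda'\cap(D+t_i)\big)\setminus\bigcup_{j<i}(D+t_j)
\]
partition $\Lambda'$. The \emph{source} of a cell $z\in P_i$ is $\hat z=z-t_i\in D$. Conditionally on the index $i$ of the first translate covering $z$, and on $t_1,\dots,t_{i-1}$, the source is uniformly distributed in $D$.

Place on $P_i$ the translate of $\omega_{P_i-t_i}$, and glue these states by Lemma \ref{glue}. We call the result $\omega'$, and write $\mathbf E$ and $\mathbf P$ for averages and probabilities with respect to the $t_i$. A cell $z\in\Lambda'$ is \emph{regular} if all cells within distance $2$ of $z$ lie in the same piece. Let $Y$ be the set of irregular cells. The cost of gluing is at most $C\gamma|Y|$.

Order the cells of $D$, and let $D_{<x}$ and $D_{\le x}$ denote the initial segments. Put $\varphi(x)=K_{D_{\le x}}(\omega)-K_{D_{<x}}(\omega)$, so that $\sum_{x\in D}\varphi(x)=K_D(\omega)$. For $P\subset D$ and $x\in P$, inequality \eqref{super} gives
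\[
K_{P\cap D_{\le x}}(\omega)-K_{P\cap D_{<x}}(\omega)\le\varphi(x).
\]
Hence $K_P(\omega)\le\sum_{x\in P}\varphi(x)$, and therefore
\begin{equation}\label{Kglued}
K_{\Lambda'}(\omega')\le\sum_{z\in\Lambda'}\varphi(\hat z)+C\gamma|Y|.
\end{equation}

Next we compare the energies $\E_z$. They depend only on the cells of $z^*$, the set of cells within distance $1$ of $z$. If $z$ is regular, no particle of $z^*$ is deleted, so $\langle\E_z\rangle_{\omega'}=\langle\E_{\hat z}\rangle_\omega$. For the other cells let
\[
\E^s=-\sum_a\Big(\mu_a+\frac\alpha2\rho^s_{\bar a}\Big)\rho^s_a,\qquad\beta(x)=\Big\langle\int_{x^*}\zeta^s\Big\rangle_\omega.
\]
The deletions change $n_a$ by a mass $O(\gamma)$ in each cell. So \eqref{weak} gives, for $z^*\subset\Lambda'$,
\[
|\langle\E_{\hat z}\rangle_\omega-\E^s|\le C\beta(\hat z)+o(1),\qquad|\langle\E_z\rangle_{\omega'}-\E^s|\le C\sum_{y\in z^*}\Big\langle\int_{\hat y}\zeta^s\Big\rangle_\omega+o(1).
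\]
If $y\in z^*$ lies in the same piece as $z$, then $\hat y\in(\hat z)^*$. Otherwise $y\in Y$. Combining these estimates with \eqref{Kglued}, we find
\begin{equation}\label{Fglued}
\F_{\Lambda'}(\omega')\le\sum_{z\in\Lambda'}\big(\varphi(\hat z)+\langle\E_{\hat z}\rangle_\omega\big)+\sum_{z\in Y}\big(C\beta(\hat z)+o(1)\big)+C|\p\Lambda'|.
\end{equation}
The mean of the first sum is exactly $|\Lambda'|\,\F_D(\omega)/|D|$.

To estimate the second sum, let $D^\circ$ be the set of cells whose $2$-neighborhood lies in $D$. Take a cell $z$ whose $2$-neighborhood lies in $\Lambda'$. If $\hat z\in D^\circ$, then $z$ is irregular only if some cell $y$ within distance $2$ was covered strictly before $z$. This event is independent of $\hat z$. For a given $y$ its probability is
\[
\frac{|(y-D)\setminus(z-D)|}{|(y-D)\cup(z-D)|}\le\frac{|\Sigma(D)|}{|D|}.
\]
Consequently $\mathbf P(z\in Y,\ \hat z=x)\le C|\Sigma(D)|/|D|^2$ for $x\in D^\circ$, and in this case $x^*\subset D$. For $x\in D\setminus D^\circ$ the same probability is at most $1/|D|$, and $x^*\subset\Sigma(D)$. Hence the mean of the second sum in \eqref{Fglued} is at most
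\[
\frac{|\Lambda'|}{|D|}\Big(C\Big\langle\int_{\Sigma(D)}\zeta^s+\frac{|\Sigma(D)|}{|D|}\int_D\zeta^s\Big\rangle_\omega+o(1)|\Sigma(D)|\Big)+C|\p\Lambda'|.
\]
On the other hand, $\mathbf E\,\F_{\Lambda'}(\omega')\ge-p_\gamma(\mu)|\Lambda'|-C'|\p\Lambda'|$ by \eqref{surface}. Divide by $|\Lambda'|$ and let $\Lambda'$ tend to $\R^d$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

The theorem will follow from the fact that intermediate densities are forbidden.

\begin{lemma}\label{gap}
Let $\eta\in(0,1)$, and let $(\gamma,\alpha,\mu)$ be sufficiently close to $(0,\alpha_0,\mu^0)$. Then $t\mapsto p_\gamma(\mu+t\one)$ cannot be differentiable at $t=0$ with derivative in $\big[\,|\rho^-|+2\eta,\ |\rho^+|-2\eta\,\big]$.
\end{lemma}

We choose the parameters in the following order: a small $\delta$, a large multiple $A$ of $8$, then $(\gamma,\alpha,\mu)$, a large integer $m$, and finally a large multiple $n$ of $m$. The terms $o(1)$ and the constants $C'$ may depend on $\delta$ and $A$, but not on $m$ or $n$.

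A \emph{block} is a cube of $A^d$ cells from the grid $A\Z^d$. Two blocks are neighbors if their closures meet, and connectedness refers to this relation. For a block $Q$, let $Q^*$ be the union of $Q$ and its neighbors. Let $\Lambda$ be a cube of $n^d$ blocks, and call its outermost layer of blocks the \emph{rim}.

A \emph{marking} is a partition of the blocks of $\Lambda$ into sets $\Gamma,G^+,G^-$ such that $\Gamma$ contains the rim and no block of $G^+$ is a neighbor of a block of $G^-$. Let $\#\Gamma$ be the number of blocks of $\Gamma$. Let $D^s$ be the union of the blocks of $G^s$ with no neighbor in $\Gamma$, and let $E^s\subset D^s$ be the union of those at distance exactly two from $\Gamma$. With a constant $C_1$ to be fixed, we associate with the marking the function of the configuration
\[
\Psi=\int_{\Lambda\setminus(D^+\cup D^-)}W-\frac{C_1}A\sum_s\Big(\int_{E^s}\zeta^s+\frac{|E^s|}{|D^s|}\int_{D^s}\zeta^s\Big).
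\]
Terms with $D^s=\emptyset$ are omitted.

\begin{claim}\label{c1}
There is $C_1$, independent of $\eta,\delta,A$, such that for every marking and every state,
\[
\F_\Lambda(\omega)\ge-p_\gamma(\mu)|\Lambda|+\langle\Psi\rangle_\omega-o(1)\#\Gamma-C'n^{d-1}.
\]
\end{claim}

\begin{proof}
For integers $j\in(A/8,A/4]$, let $D^s_j$ consist of the cells whose $j$-neighborhood lies in $D^s$. Put $U_j=\Lambda\setminus(D^+_j\cup D^-_j)$. Then
\[
|D^s_j|\ge2^{-d}|D^s|,\qquad|U_j|\le5^dA^d\#\Gamma,\qquad\Sigma(D^s_j)\subset E^s,
\]
and each cell belongs to at most six of the sets $\Sigma(D^s_j)$. Superadditivity gives
\[
\F_\Lambda(\omega)\ge\F_{D^+_j}(\omega)+\F_{D^-_j}(\omega)+\F_{U_j}(\omega).
\]
We apply Theorem \ref{leaves} to the first two terms, and Lemmas \ref{local} and \ref{limit} to the third. Since $g_a$ is Lipschitz, $|g_a(u_a(x))-g_a(u_a(y))|\le C(\zeta^s(x)+\zeta^s(y))$. Hence
\[
|I(U_j)|\le C\sum_s\int_{\Sigma(D^s_j)}\zeta^s+C|\p\Lambda|.
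\]
Averaging over the $A/8$ values of $j$ and using $W\ge0$, we obtain the claim.
\end{proof}

Call a marking \emph{admissible} if for some integer $k\ge1$ every component of $\Gamma$ has at least $k$ blocks, and $\#\Gamma\ge\delta n^dk^{-d-2}$.

\begin{claim}\label{c2}
The Gibbs state $\omega$ in $\Lambda$ satisfies
\[
\Big\langle\max\Big\{0,\ \max_{\text{\rm admissible}}\big(\Psi-o(1)\#\Gamma\big)\Big\}\Big\rangle_\omega\le C'n^{d-1}.
\]
\end{claim}

\begin{proof}
We first count the admissible markings with $\#\Gamma=j$. For a given $k\le j$ there are at most $j/k$ components. The number of ways to choose one block from each is at most
\[
\sum_{i\le j/k}\binom{n^d}{i}\le\Big(\frac{en^dk}{j}\Big)^{j/k}\le\Big(\frac{ek^{d+3}}\delta\Big)^{j/k}\le(C/\delta)^j.
\]
Starting from these blocks, we explore $\Gamma$ by examining at most $3^dj$ blocks, each of which belongs to $\Gamma$, $G^+$ or $G^-$. The outcomes determine the marking, because every component of $\Lambda\setminus\Gamma$ has a block next to $\Gamma$. Summing over $k$, we find at most $L^j$ markings, where $L=C/\delta$. So the weights $\pi=\frac12(2L)^{-\#\Gamma}$ have sum at most $\frac12$.

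If one particle is moved by a microscopic distance $h$, then $u_a$ changes by at most $C\gamma^{d+1/2}h$ in $L^1$, and only near that particle. There are at most $C\gamma^{-d}A^d\#\Gamma$ particles within distance $1$ of $\Lambda\setminus(D^+\cup D^-)$ or of $E^\pm$. The remaining particles enter $\Psi$ only with the factor $|E^s|/|D^s|\le1$. For the microscopic gradient we thus have
\[
\|\nabla(\gamma^{-d}\Psi)\|_\infty^2\le C\gamma^{1-d}\Big(A^d\#\Gamma+\sum_s\frac{|E^s|^2}{|D^s|}\Big)=o(1)\gamma^{-d}\#\Gamma.
\]

Now apply Lemma \ref{select}, in microscopic units, to the lower bounds of Claim \ref{c1}. We include, with weight $\frac12$, the bound $\F_\Lambda\ge-p_\gamma(\mu)|\Lambda|-C'n^{d-1}$ from \eqref{surface}. For each marking the loss, in the present units, is $o(1)\#\Gamma$. The claim follows because the Gibbs state satisfies $\F_\Lambda(\omega)\le-p_\gamma(\mu)|\Lambda|+C'n^{d-1}$.
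\end{proof}

Divide $\Lambda$ into $m^d$ equal subcubes $q$, and let $r_q=\sum_an_a(q)/|q|$. Call a configuration \emph{mixed} if
\[
|\rho^-|+\eta\le r_q\le|\rho^+|-\eta\quad\text{for all }q.
\]

\begin{claim}\label{c3}
Suppose that $\delta$ is small and $A$ is large, depending on $\eta$. Then there is $\tau>0$, depending only on $\delta$ and $A$, with the following property. For large $m$ and then large $n$, every mixed configuration has an admissible marking with
\[
\#\Gamma\ge c\,\eta\,m\,n^{d-1}\qquad\text{and}\qquad\Psi\ge\tau\,\#\Gamma.
\]
\end{claim}

\begin{proof}
A block $Q$ of $\Lambda$ outside the rim has \emph{type $s$} if $\int_{Q^*}\zeta^s\le\delta A^d$. All other blocks of $\Lambda$, including the rim, are \emph{bad}. Since $\zeta^++\zeta^-\ge|\rho^+|-|\rho^-|>2\delta$, equal or neighboring blocks cannot have opposite types. A \emph{contour} is a component of the set of bad blocks. Its \emph{size} is the side, in blocks, of the smallest cube containing it. A contour of size $k$ has at least $k$ blocks, and the contour containing the rim has size $n$.

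Let $\Gamma_k$ be the union of the contours of size at least $k$. Let $k_0$ be the least $k$ such that
\[
\#\Gamma_k>\delta n^dk^{-d-2}.
\]
Then $k_0\le n$. We take $\Gamma=\Gamma_{k_0}$, and call the contours outside $\Gamma$ \emph{small}.

The \emph{hull} of a small contour is its union with the finite components of its complement. Any other contour which meets the hull lies inside it and is small. The blocks outside the hull and next to it are not bad. They form a connected set \cite{T}, and so they all have the same type. The maximal hulls are disjoint, and they touch neither each other nor $\Gamma$. Assign each maximal hull to $G^s$, where $s$ is the type of its outer neighbors. Assign every remaining block outside $\Gamma$ according to its own type. This defines an admissible marking.

Every block of $E^s$ is a neighbor of a block of $G^s$ which touches $\Gamma$. The latter is in no hull, so it has type $s$. Hence
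\begin{equation}\label{collar}
\int_{E^s}\zeta^s\le\delta|E^s|\le C\delta A^d\#\Gamma.
\end{equation}
By the choice of $k_0$, the number of blocks in the hulls is at most
\begin{equation}\label{hulls}
\sum_{k<k_0}k^d\,\#\Gamma_k\le2\delta n^d.
\end{equation}
We now show that
\begin{equation}\label{pure}
\int_{D^s}\zeta^s\le\frac{C\delta}\eta|D^s|\qquad\text{and}\qquad\#\Gamma\ge c\,\eta\,m\,n^{d-1}.
\end{equation}
If $k_0=1$, there are no hulls and $\#\Gamma>\delta n^d$. So \eqref{pure} holds for large $n$.

If $k_0>1$, then $\#\Gamma\le\#\Gamma_1\le\delta n^d$. By \eqref{hulls}, in at least half of the subcubes $q$ the set $\Gamma$ and the hulls together occupy a fraction at most $6\delta$. Let $\theta^s$ be the fraction of such a subcube occupied by $G^s$. For large $n$ we have
\[
\theta^++\theta^-=1+O(\delta),\qquad r_q=\theta^+|\rho^+|+\theta^-|\rho^-|+O(\delta).
\]
Since the configuration is mixed and $\delta$ is small compared with $\eta$, it follows that $\theta^\pm\ge c\eta$. The set $\Gamma$ separates $G^+$ from $G^-$. By the isoperimetric inequality, it has at least $c\eta(n/m)^{d-1}$ blocks in $q$. Summing over these subcubes gives the second bound in \eqref{pure}. Furthermore, $|D^s|\ge(c\eta-3^d\delta)|\Lambda|$, and $\int_{D^s}\zeta^s\le C\delta|\Lambda|$ by \eqref{hulls}. This gives the first bound.

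If $m$ is large, \eqref{pure} shows that at least half of the blocks of $\Gamma$ are outside the rim. Lemma \ref{peierls} applies to each of them, and the corresponding cubes $Q^*$ lie in $\Lambda\setminus(D^+\cup D^-)$ and have bounded overlap. With \eqref{collar} and \eqref{pure} we conclude that
\[
\Psi\ge\Big(c\,\delta^{1-1/d}-\frac{C\delta}\eta\Big)A^{d-1}\#\Gamma.
\]
The bracket is positive for small $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gap}]
Suppose that the derivative exists and equals a number $r$ in the stated interval. Let $\omega$ be the Gibbs state in $\Lambda$, and fix $m$ and $t>0$. Cutting $\Lambda$ into the subcubes $q$ changes the attraction by $O(n^{d-1})$. In each subcube apply \eqref{number}, and then apply \eqref{surface} at $\mu+t\one$ or $\mu-t\one$, depending on the particle numbers. We obtain
\[
-p_\gamma(\mu)|\Lambda|+O(n^{d-1})\ge\F_\Lambda(\omega)\ge\sum_q|q|\Big\langle\max_\pm\big(\pm tr_q-p_\gamma(\mu\pm t\one)\big)\Big\rangle_\omega-O(n^{d-1}).
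\]
Divide by $t|\Lambda|$, and let $n\to\infty$ and then $t\to0$. It follows that $\langle|r_q-r|\rangle_\omega\to0$ for every $q$. So for large $n$ the configuration is mixed with probability at least $\frac12$.

Take $(\gamma,\alpha,\mu)$ so close to $(0,\alpha_0,\mu^0)$ that the term $o(1)$ in Claim \ref{c2} is less than $\tau/2$. Then Claims \ref{c2} and \ref{c3} give
\[
\tfrac14\,\tau\,c\,\eta\,m\,n^{d-1}\le C'n^{d-1}.
\]
Since $C'$ does not depend on $m$, this is false for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take any sequence $(\gamma,\alpha,\mu)\to(0,\alpha_0,\mu^0)$. By Lemma \ref{limit}, which holds at every $\mu^0$, the convex functions $p_\gamma$ converge locally uniformly to the function \eqref{vdw} with $\alpha=\alpha_0$. Its subdifferential at $\mu^0$ is $[\rho^-,\rho^+]$.

Hence there are $t_\gamma\to0$ at which $\frac12(|\rho^-|+|\rho^+|)$ is a subgradient of $t\mapsto p_\gamma(\mu+t\one)$. This function is differentiable at almost every $t$. By Lemma \ref{gap}, for every $\eta>0$ its derivative near $t_\gamma$ eventually avoids the interval $[\,|\rho^-|+2\eta,|\rho^+|-2\eta\,]$. By monotonicity, the left derivative at $t_\gamma$ is at most $|\rho^-|+o(1)$, and the right derivative is at least $|\rho^+|-o(1)$.

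These two derivatives are the minimum and the maximum of $|\rho|$ on the convex set $\p p_\gamma(\mu+t_\gamma\one)$. All limit points of these sets lie in $[\rho^-,\rho^+]$. Therefore the sets converge to this segment.
\end{proof}

\section{Proofs of Theorem \ref{t2} and Theorem \ref{t3}}

We return to the original units. The function $p_0$ is jointly convex in $(\mu,\alpha)$. For every maximizer $\rho$ of \eqref{vdw}, the vector $(\rho,\frac12\sum_a\rho_a\rho_{\bar a})$ is a subgradient of $p_0$.

\begin{proof}[Proof of Theorem \ref{t3}]
Three distinct maximizers give three points on a parabola, so the subdifferential has an interior point. Subdifferentials at distinct points have disjoint interiors. Hence this happens for only countably many $(\mu,\alpha)$. For every other $\alpha$, each point where $p_0$ is not differentiable in $\mu$ has exactly two maximizers. If $F$ is not convex, it has a double tangent, which gives such a point. Since $f_1$ is finite on an interval, $F$ is not convex for large $\alpha$.

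For classical hard spheres, only $\alpha/T$ and $\mu/T$ matter. Let $J$ be the normalized indicator function of the unit ball, and let $\gamma=1/R$. Then the square-well fluid is the system \eqref{H1} with $\alpha=|B_R|$. By Theorem \ref{t1}, it has a first-order transition whenever $R$ is large and $|B_R|/T$ lies in a certain open interval.
\end{proof}

For two species we use the following criterion.

\begin{lemma}\label{criterion}
For almost every $(\alpha,\lambda)$ the following holds. Suppose that there are $\kappa,\ve>0$ and a density $\hat\rho$ such that
\begin{equation}\label{crit}
|\lambda|\le\kappa,\quad\alpha\ve\le\kappa,\quad\ve<|\hat\rho|,\quad F(\hat\rho)\le-4\kappa|\hat\rho|,\quad b:=-\min(f_1+f_2)<\kappa\ve/2.
\end{equation}
Then $(\alpha,\lambda)$ is a coexistence pair, with $|\rho^-|\le2b/\kappa$ and $|\rho^+|>\ve$.
\end{lemma}

\begin{proof}
For a convex function on $\R^3$, the points where the subdifferential has dimension at least two form a set of $\sigma$-finite length \cite{AAC}. We exclude the projection of this set to the $(\alpha,\mu_1-\mu_2)$-plane, which is a null set. The points $(\rho_1,\rho_2,\rho_1\rho_2)$ given by the maximizers are then collinear.

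If there are three or more of them, their line lies in the surface $z=xy$. So one of $\rho_1,\rho_2$ is constant on the set of maximizers. Since $F$ is convex in the other variable, this set is an interval. It therefore suffices to find $\mu$ for which the set of maximizers is disconnected.

Let $\mu=(t+\lambda/2,\,t-\lambda/2)$ with $t\le-2\kappa$. For $|\rho|\le\ve$, condition \eqref{crit} gives
\[
\mu\cdot\rho-F(\rho)\le b-\tfrac\kappa2|\rho|.
\]
The maximum is nonnegative because $F(0)=0$. So no maximizer has $2b/\kappa<|\rho|\le\ve$. For very negative $t$, all maximizers have $|\rho|<\ve$. For $t=-2\kappa$ we have $\mu\cdot\hat\rho-F(\hat\rho)\ge\frac32\kappa|\hat\rho|>b$, so all maximizers have $|\rho|>\ve$.

Consider the set of $t\le-2\kappa$ having a maximizer with $|\rho|<\ve$, and the set of $t\le-2\kappa$ having one with $|\rho|>\ve$. Both are closed and nonempty, and together they cover the half-line. So they intersect. At a common point the set of maximizers is disconnected.
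\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For (i), fix $\hat\rho$ with positive components and $f_a(\hat\rho_a)<\infty$. Then \eqref{crit} holds for all large $\alpha$ and all $|\lambda|<1$, with $\ve$ a small constant and $\kappa=\ve\alpha$.

For (ii), let $e_a(r)$ be the ground state energy density of species $a$ without attraction. Then $f_a\le e_a$ at every temperature. Comparison with the ideal gas gives
\[
f_a(r)\ge-Tr-p^a(-T)\ge-Tr-CT^{1+d/2}.
\]
Hence $b\le CT$ for $T\le1$.

As $r\to0$, bosons satisfy $e_a(r)\le\frac12U_{aa}r^2(1+o(1))$ for $d=3$, and $e_a(r)=o(r^2)$ for $d=2$ (see \cite[Chapters 2 and 3]{LSSY}). For $d=2$ and either statistics, placing each particle in its own box gives $e_a(r)\le Cr^2$ for small $r$. Under either assumption in (ii), we can therefore choose the ratio $\hat\rho_1/\hat\rho_2$, and then a small $|\hat\rho|$, so that
\[
e_1(\hat\rho_1)+e_2(\hat\rho_2)<\alpha_*\hat\rho_1\hat\rho_2.
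\]
Now choose $\kappa$ small, and then $\ve$ small, both independent of $T$. Then \eqref{crit} holds for all $(\alpha,\lambda)$ near $(\alpha_*,0)$ and all small $T$. Lemma \ref{criterion} completes the proof.
\end{proof}

\end{document}
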